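\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\title{On ergodic integrals and rational ergodicity for horocycle flows on non-abelian covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotics in measure of the ergodic integrals of the horocycle flow on every regular cover of a closed hyperbolic surface on which this flow is ergodic. They are given by the heat kernel of the cover, evaluated along the geodesic flow. We deduce that the horocycle flow is rationally ergodic if and only if the deck group is virtually nilpotent. For these groups we prove a second order ergodic theorem, which extends the unique ergodicity theorem of Ledrappier and Sarig beyond $\Z^d$-covers.
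\\[3mm] {\it 2020 Mathematics Subject Classification.} Primary 37A40, Secondary 37A17, 37D40, 58J35
\\[1mm] {\it Keywords and phrases.} horocycle flow, nilpotent cover, rational ergodicity, local limit theorem, heat kernel
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $(\phi_t)_{t\in\R}$ be a conservative ergodic flow preserving an infinite measure $m$. For $f\in L^1(m)$, write $S_Tf=\int_0^Tf\circ\phi_t\diff t$ and $m(f)=\int f\diff m$. By Hopf's ratio ergodic theorem, all positive integrable observables have ergodic integrals of the same order along a typical orbit. This order has to depend on the orbit: by a theorem of Aaronson \cite[Theorem 2.4.2]{A97}, there is no $a(T)$ for which $S_Tf/a(T)\to m(f)$ almost everywhere for all $f$.

Two problems take the place of Birkhoff's theorem. The first is to find an explicit function $\Phi_T$, independent of $f$, such that
\begin{equation}\label{eq:goal}
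S_Tf(x)=\big(m(f)+o(1)\big)\,\Phi_T(x).
\end{equation}
The second is to decide whether $\Phi_T$ fluctuates around a deterministic scale $a(T)$, so that $m(f)$ can be recovered by averaging a second time.

We solve both problems for the horocycle flow $x\mapsto xu_t$ on the unit tangent bundle $X$ of a regular cover $M$ of a closed hyperbolic surface, with $m$ the volume. The deck group $D$ can be any finitely generated group. Kaimanovich \cite{K00} showed that this flow is ergodic exactly when $M$ is \emph{Liouville}, that is, when all bounded harmonic functions on $M$ are constant. This is the case, for instance, when $D$ is polycyclic or has subexponential growth \cite{K86}.

For $D=\Z^d$, both problems were solved by Ledrappier and Sarig \cite{LS06}, whose paper is the closest earlier work. There $\Phi_T(x)$ is essentially
\begin{equation}\label{eq:LS}
\frac{c\,T}{s^{d/2}}\exp\Big(-\frac{|\xi(xa_s)|^2}{2s}\Big),\qquad s=\log T,
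\end{equation}
where $x\mapsto xa_s$ is the geodesic flow, $\xi$ is the $\Z^d$-coordinate and $|\cdot|$ is a suitable Euclidean norm. They concluded that, among the infinitely many ergodic invariant Radon measures, only the volume obeys a generalized law of large numbers. Their analysis has been extended to surfaces with cusps \cite{LS08} and to variable curvature \cite{CR}, and applied to generic points \cite{SS} and joinings \cite{Pan}. Parallel results for translation flows are in \cite{ADDS,BFRT,ACRT,DS}. In all these works the deck group is abelian. The invariant Radon measures are classified for every $D$ \cite{LS07}, but to our knowledge the two problems above have remained open for all $D$ that are not virtually abelian, starting with the Heisenberg group. See \cite{Sa} for a survey.

Our starting point is the method of Bruin, Fougeron, Ravotti and Terhesiu \cite{BFRT}. They use renormalization to turn a long ergodic integral into the integral, over an arc of bounded length, of a high iterate of a transfer operator on the cover. An operator local limit theorem then replaces this iterate by a density that is almost constant along the arc. For the horocycle flow, the renormalization is
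\begin{equation}\label{eq:renorm}
u_ta_s=a_su_{e^{-s}t}.
\end{equation}
The local limit theorem of \cite{BFRT} is obtained by twisting the transfer operator with the characters of $\Z^d$. We expand in the characters of the circle fibres of $X\to M$ instead, and we compare with the heat kernel of $M$ in place of a Gaussian. No harmonic analysis on $D$ is needed.

Let $p_t(z,z')$ be the kernel of $e^{t\Delta}$ on $M$, let $\pi\colon X\to M$ be the projection, and fix $o\in M$. We normalize $m$ so that $\pi_*m$ is the hyperbolic area. Convergence \emph{locally in measure} means convergence in measure on every set of finite volume.

\begin{thm}\label{thm:main1}
Suppose that the horocycle flow on $(X,m)$ is ergodic. Then for every $f\in L^1(X)$,
\[
\int_0^Tf(xu_t)\diff t=\big(m(f)+o(1)\big)\;T\;p_{\log T}\big(o,\pi(xa_{\log T})\big)\qquad\text{as }T\to\infty,
\]
where $o(1)$ tends to zero locally in measure.
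\end{thm}

For the second problem we use two notions due to Aaronson \cite{A77,A97}. Given a set $A$ with $0<m(A)<\infty$, put $a_A(T)=m(A)^{-2}\int_AS_T\one_A\diff m$. A conservative ergodic flow is \emph{rationally ergodic} if $\int_A(S_T\one_A)^2\diff m=O(a_A(T)^2)$ for some such $A$. It is \emph{weakly rationally ergodic} if, for some such $A$,
\begin{equation}\label{eq:wre}
\lim_{T\to\infty}\frac1{a_A(T)}\int_BS_T\one_{B'}\diff m=m(B)\,m(B')\qquad\text{for all measurable }B,B'\subset A.
\end{equation}
The first property implies the second, and $a_A$ is then called the \emph{return sequence}.

\begin{thm}\label{thm:main2}
For a regular cover of a closed hyperbolic surface, the following are equivalent:
\begin{enumerate}
\item[(i)] the horocycle flow is rationally ergodic;
\item[(ii)] the horocycle flow is weakly rationally ergodic;
\item[(iii)] the deck group $D$ is virtually nilpotent.
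\end{enumerate}
When they hold, the return sequence is asymptotic to $a(T)=T\,p_{2\log T}(o,o)\asymp T(\log T)^{-d/2}$, where $d$ is the degree of polynomial growth of $D$. Moreover, for every $f\in L^1(X)$ and $m$-a.e.\ $x$,
\begin{equation}\label{eq:second}
\lim_{N\to\infty}\frac1{\log\log N}\int_3^N\frac{S_Tf(x)}{a(T)}\,\frac{\diff T}{T\log T}=m(f).
\end{equation}
\end{thm}

For example, $a(T)\asymp T/(\log T)^2$ on a Heisenberg cover. If $D$ is polycyclic of exponential growth, or has intermediate growth, then the flow is ergodic but its ergodic integrals have no deterministic scale; see Theorem~\ref{thm:noscale}. Unlike \cite{BFRT}, we only treat the leading term of the asymptotics.

Section~\ref{sec:covers} fixes the notation, lists the known facts that we use, and proves an entropy bound for the time derivative of the heat kernel. Section~\ref{sec:llt} contains the precise results, the local limit theorem and the proofs. An estimate for spherical functions is proved in the Appendix.

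\section{Regular covers and their heat kernels}\label{sec:covers}

Let $G=\mathrm{PSL}_2(\R)$, let $\Gamma_0<G$ be a torsion-free cocompact lattice, and let $\Gamma$ be a normal subgroup of $\Gamma_0$. We set $D=\Gamma_0/\Gamma$, $M_0=\Gamma_0\backslash\Hy$, $M=\Gamma\backslash\Hy$, $X=\Gamma\backslash G$ and $\pi(\Gamma g)=\Gamma gi$. The hyperbolic distance is denoted by $\rho$. Functions on $M$ are also regarded as functions on $X$; this does not change their $L^p$ norms. The letters $c,C$ stand for positive constants that may change from line to line.

\subsection{Flows and circle means}

Consider the matrices
\[
\mathsf X=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\mathsf Y=\frac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\Theta=\frac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad
u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},
\]
and put $a_s=\exp(s\mathsf X)$ and $k_\theta=\exp(\theta\Theta)$. Right multiplication by $k_\theta$ rotates the fibres of $\pi$ by the angle $\theta$. The \emph{transfer operator} of the geodesic flow is $\cL_sf(y)=f(ya_{-s})$. For a function $f$ on $M$,
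\[
\sigma_sf(y)=\frac1{2\pi}\int_{-\pi}^{\pi}\cL_sf(yk_\theta)\diff\theta
\]
is the mean of $f$ over the circle of radius $s$ about $\pi(y)$. If $x$ has law $f\diff m$, then $\pi(xa_s)$ has density $\sigma_sf$.

The operators $\sigma_s$ are symmetric, preserve positivity and integrals, and are contractions of every $L^p(M)$. They commute with each other, with the Laplacian $\Delta\le0$, and with $P_t=e^{t\Delta}$. For $f\in C_c^\infty(M)$ they satisfy Darboux's equation (see \cite{He}), which we record together with its integrated form:
\begin{equation}\label{eq:darboux}
(\partial_s^2+\coth s\,\partial_s)\sigma_sf=\sigma_s\Delta f,\qquad
\partial_s\sigma_sf=\int_0^s\frac{\sinh r}{\sinh s}\,\sigma_r\Delta f\diff r.
\end{equation}
Note that $\sinh r/\sinh s\le e^{r-s}$ for $0\le r\le s$.

For $\chi\in C_c^\infty(G)$, write $\chi*F(y)=\int_G\chi(g)F(yg)\diff g$. We call $\chi$ a \emph{radial mollifier} if it is a probability density invariant under left and right multiplication by the $k_\theta$. On functions on $M$, a radial mollifier acts as an average of the operators $\sigma_r$, so it commutes with $\sigma_s$.

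\subsection{The heat kernel and the deck group}

Write $p_t^z=p_t(z,\cdot)$ and $q_t=p_t^o$. Let $H_z(t)=-\int_Mp_t^z\log p_t^z$ be the entropy, which depends only on $t$ and on the image of $z$ in $M_0$. We use the following known results.

\begin{itemize}
\item[(K1)] Since $M$ has bounded geometry, $p_t^z$ is a positive probability density that tends to $0$ at infinity, locally uniformly in $t$. The kernels $p_t$, $t\ge1$, are uniformly bounded. For $z$ in a given compact set and $t\ge1$ we have $p_t^z\le Cq_{t+1}$. The entropy is finite, and $H_z'(t)=\int_M|\nabla p_t^z|^2/p_t^z$. See \cite{LY,K86}.

\item[(K2)] If $M$ is Liouville, then $H_o(t)=o(t)$ as $t\to\infty$ \cite{K86}.

\item[(K3)] If $D$ is virtually nilpotent, with growth of degree $d$, then $M$ satisfies the parabolic Harnack inequality at all scales \cite{CS}. Consequently (see \cite[Chapter 5]{SC}), $M$ is Liouville, and there is $\eta\in(0,\frac12]$ such that for $1\le t\le t'$ and all $z,y,y'\in M$,
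\begin{gather}
c\,t^{-d/2}e^{-C\rho(z,y)^2/t}\le p_t(z,y)\le C\,t^{-d/2}e^{-c\rho(z,y)^2/t},\label{eq:gauss}\\
|p_t(z,y)-p_{t'}(z,y')|\le C\,t^{-d/2}\Big(\frac{t'-t+\rho(y,y')^2}{t}\Big)^{\eta}.\label{eq:holder}
\end{gather}

\item[(K4)] If $D$ is not virtually nilpotent, then $\|q_t\|_\infty=O(t^{-n})$ as $t\to\infty$, for every $n$. This is Varopoulos's theorem combined with Gromov's theorem \cite{Gr}; see \cite[Chapters VI and X]{VSC}.
\end{itemize}

\subsection{Entropy and the time derivative}

For $\beta\ge0$, set
\[
I_\beta^z(r)=\int_M\frac{|\nabla p_r^z|^2}{p_r^z+\beta},\qquad\text{so that }I_0^z=H_z'.
\]
Entropy increments are a familiar way to control the variation of the heat kernel in space \cite{K86,BDKY}. The next lemma controls its variation in time. The proof is a semigroup interpolation of the kind used throughout \cite{BGL}.

\begin{lemma}\label{lem:entropy}
For $t>0$, $\beta\ge0$ and real $h\in L^2(M)\cap L^\infty(M)$,
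\[
\Big|\int_Mh\,\partial_tp_t^z\Big|^2\le\frac2{t^2}\big(\|h\|_\infty^2+\beta\|h\|_2^2\big)\int_{t/2}^tI_\beta^z(r)\diff r.
\]
If $\beta>0$, then also $\int_1^\infty I_\beta^z(r)\diff r\le\log(1+\|p_1^z\|_\infty/\beta)$.
\end{lemma}

\begin{proof}
Let $h_r=P_{t-r}h$. For every $0<r<t$,
\begin{equation}\label{eq:interp}
\int_Mh\,\partial_tp_t^z=\int_Mh_r\,\Delta p_r^z=-\int_M\nabla h_r\cdot\nabla p_r^z.
\end{equation}
Let $(B_r)$ be the diffusion generated by $\Delta$ and started at $z$. Then $h_r(B_r)$ is a martingale bounded by $\|h\|_\infty$, with quadratic variation $2\int|\nabla h_r|^2(B_r)\diff r$. Also $\partial_r\|h_r\|_2^2=2\|\nabla h_r\|_2^2$. Hence
\[
2\int_0^t\!\int_M(p_r^z+\beta)|\nabla h_r|^2\diff r\le\|h\|_\infty^2+\beta\|h\|_2^2.
\]
Averaging \eqref{eq:interp} over $r\in(t/2,t)$ and applying the Cauchy--Schwarz inequality with the weight $p_r^z+\beta$ gives the first claim.

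For the second, let $\Psi(x)=(x+\beta)\log(1+x/\beta)-x$. Then $\Psi'(0)=0$ and $\Psi''(x)=1/(x+\beta)$, so $\partial_r\int_M\Psi(p_r^z)=-I_\beta^z(r)$. It remains to note that $0\le\Psi(x)\le x\log(1+x/\beta)$.
\end{proof}

\begin{lemma}\label{lem:liouville}
Suppose that $M$ is Liouville. Then, as $t\to\infty$:
\begin{enumerate}
\item[(a)] $\|\Delta P_t\|_{L^1\to L^1}=o(t^{-1/2})$;
\item[(b)] $\|\nabla q_t\|_1\to0$;
\item[(c)] $\|P_tf-m(f)q_t\|_1\to0$ for every $f\in L^1(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ lie in a compact fundamental domain for $D$, and let $t\ge1$. By (K1) we can write $q_{t+1}=C^{-1}p_t^z+(1-C^{-1})\tilde q$ with $C\ge2$, where $\tilde q$ is a probability density bounded by $2\|q_{t+1}\|_\infty$. Entropy is concave, and it is bounded below on uniformly bounded densities. Thus $-C\le H_z(t)\le CH_o(t+1)+C'$, and (K2) gives $\sup_z|H_z(t)|=o(t)$.

(a) Lemma~\ref{lem:entropy} with $\beta=0$ gives $\|\partial_tp_t^z\|_1^2\le2t^{-2}(H_z(t)-H_z(t/2))=o(1/t)$, uniformly in $z$.

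(b) For $1\le r\le t-1$, the semigroup property and the Cauchy--Schwarz inequality give
\[
\|\nabla q_t\|_1\le\int_Mq_{t-r}(z)\,\|\nabla p_r^z\|_1\diff z\le C\int_{M_0}H_z'(r)^{1/2}\diff z.
\]
Here we used that the sum of $q_{t-r}$ over a $D$-orbit is the heat kernel of $M_0$, which is bounded. Squaring and averaging over $r$ gives $\|\nabla q_t\|_1^2=o(1)$.

(c) By the Liouville property and the Hahn--Banach theorem, $\Delta C_c^\infty(M)$ is dense in the space of integrable functions with integral zero. By (a), $P_t\to0$ strongly on this space. Apply this to $P_1f-m(f)q_1$.
\end{proof}

\subsection{Ergodic properties}

We need two known results on the horocycle flow.

\begin{itemize}
\item[(E1)] The flow is ergodic for $m$ if and only if $M$ is Liouville \cite{K00}. It is then conservative, since $m$ is not carried by one orbit. So Hopf's ratio ergodic theorem applies.

\item[(E2)] If $D$ is virtually nilpotent, then every ergodic invariant Radon measure that is not proportional to $m$ is multiplied by a constant different from $1$ by some deck transformation. This is part of the classification of these measures in \cite{LS07}, by the homomorphisms from a nilpotent subgroup of finite index to $\R$.
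\end{itemize}

\begin{lemma}\label{lem:exact}
If the horocycle flow is ergodic, then $\|\sigma_sh\|_1\to0$ as $s\to\infty$ for all $h\in L^1(M)$ with $m(h)=0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a radial mollifier. If $F=\varphi(\cdot\,u_t)-\varphi$ with $\varphi\in L^1(X)$, then by \eqref{eq:renorm},
\[
\|\chi*\cL_sF\|_1\le\|\varphi\|_1\int_G|\chi(gu_{-te^{-s}})-\chi(g)|\diff g\longrightarrow0.
\]
By ergodicity and the Hahn--Banach theorem, such $F$ span a dense subspace of $\{F\in L^1(X):m(F)=0\}$. Therefore $\sigma_s(\chi*h)=\chi*\sigma_sh=\chi*\cL_sh$ tends to $0$ in $L^1$. Finally, $\chi$ can be chosen so that $\|\chi*h-h\|_1$ is arbitrarily small.
\end{proof}

\section{Ergodic integrals and rational ergodicity via the heat kernel}\label{sec:llt}

We work under one of the following hypotheses.
\begin{itemize}
\item[(H1)] The horocycle flow is ergodic; equivalently, $M$ is Liouville.
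\item[(H2)] The group $D$ is virtually nilpotent, with growth of degree $d$.
\end{itemize}
By (K3) and (E1), hypothesis (H2) implies (H1). Whenever $T$ and $s$ appear together, $T=e^s$.

\subsection{Main results}

\begin{thm}\label{thm:f}
\begin{enumerate}
\item[I.] Assume (H1). For every $f\in L^1(X)$, as $T\to\infty$,
\[
\frac{S_Tf(x)}{T\,q_s(xa_s)}\longrightarrow m(f)\qquad\text{locally in measure.}
\]
\item[II.] Assume (H2). As $T\to\infty$,
\[
S_Tf(x)=m(f)\,T\,q_s(xa_s)+o(Ts^{-d/2}).
\]
This holds uniformly in $x\in X$ if $f\in C_c(M)$, and for a.e.\ $x$ if $f\in L^1(X)$.
\end{enumerate}
\end{thm}

Following \cite{A97,LS06}, a \emph{generalized law of large numbers} for an invariant measure $\mu$ is a map $\mathsf L\colon\{0,1\}^{[0,\infty)}\to[0,\infty]$ with the following property: for every Borel set $B$ of finite measure, $\mathsf L\big((\one_B(xu_t))_{t\ge0}\big)=\mu(B)$ for $\mu$-a.e.\ $x$.

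\begin{thm}\label{thm:nil}
Assume (H2), and let $a(T)=T\,p_{2s}(o,o)$.
\begin{enumerate}
\item[(i)] Let $A$ be the preimage in $X$ of an embedded disc in $M$. Then $a_A(T)\sim a(T)\asymp Ts^{-d/2}$, $\|S_T\one_A\|_\infty=O(a(T))$, and \eqref{eq:wre} holds. In particular, the flow is rationally ergodic.
\item[(ii)] For every $f\in L^1(X)$, \eqref{eq:second} holds almost everywhere.
\item[(iii)] Up to scaling, $m$ is the only ergodic invariant Radon measure that has a generalized law of large numbers.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:noscale}
Assume (H1), and suppose that $D$ is not virtually nilpotent. For every continuous $a\colon[1,\infty)\to(0,\infty)$ there is a sequence $T_n\to\infty$ such that, for all non-negative $f\in L^1(X)$ with $m(f)>0$,
\[
\Big|\log\frac{S_{T_n}f}{a(T_n)}\Big|\longrightarrow\infty\qquad\text{locally in measure.}
\]
In particular, the flow is not weakly rationally ergodic.
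\end{thm}

Theorem~\ref{thm:main1} is Theorem~\ref{thm:f}.I. Theorem~\ref{thm:main2} follows from Theorems~\ref{thm:nil} and~\ref{thm:noscale}, because weak rational ergodicity includes ergodicity.

\subsection{Strategy of the proof}

By \eqref{eq:renorm} we have $xu_{Tt}=xa_su_ta_{-s}$, and so
\begin{equation}\label{eq:obs}
S_Tf(x)=T\int_0^1\cL_sf(xa_su_t)\diff t.
\end{equation}
This is the counterpart of the identity on which \cite[Section 3.2]{BFRT} is based. We have to show that $\cL_sf$, averaged over a unit horocycle arc, is close to $m(f)q_s$.

To treat both hypotheses at once, for a function $F$ on $X$ we put
\[
\|F\|_{(s)}=\|F\|_1\quad\text{when working under (H1)},\qquad
\|F\|_{(s)}=(1+s)^{d/2}\|F\|_\infty\quad\text{under (H2)}.
\]
A family $(F_s)$ is \emph{negligible} if $\|F_s\|_{(s)}\to0$ as $s\to\infty$. Both norms are monotone in $|F|$ and invariant under right translations, and $\|q_s\|_{(s)}$ is bounded for $s\ge1$. By Lemma~\ref{lem:liouville}(b), respectively by \eqref{eq:holder},
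\begin{equation}\label{eq:flat}
q_s(\cdot\,g)-q_s\quad\text{is negligible, uniformly for $g$ in a compact subset of $G$.}
\end{equation}

The proofs rest on two propositions. The first identifies the zeroth Fourier coefficient of $\cL_sf$ along the fibres. It is proved in Sections~\ref{sec:H2} and~\ref{sec:H1}.

\begin{prop}\label{prop:circle}
Assume (H1) or (H2). For every $f\in C_c^\infty(M)$, the family $\sigma_sf-m(f)q_s$ is negligible.
\end{prop}

Together with Theorem~\ref{thm:f}, this shows that $S_Tf/T$ behaves in law like $m(f)q_s(B_s)$, where $(B_s)$ is the diffusion generated by $\Delta$ and started at $o$. A deterministic scale for $S_Tf$ would therefore force a definite part of the heat to stay near one level of $q_s$. The second proposition, proved in Section~\ref{sec:levels}, says that such a level can only decay polynomially.

\begin{prop}\label{prop:levels}
Let $t_0\ge2$, let $K,c>0$, and let $L\colon[t_0,\infty)\to\R$ be continuous. Suppose that
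\[
\int_{\{|\log q_t+L(t)|\le K\}}q_t\ \ge\ c\qquad\text{for all }t\ge t_0.
\]
Then there is $C$ such that $L(t)\le C\log t$ for all $t\ge t_0$.
\end{prop}

\subsection{An operator local limit theorem along horocycle arcs}

\begin{prop}\label{prop:llt}
Assume (H1) or (H2). For every $f\in C_c(M)$ and every compact interval $J\subset\R$, the family
\[
y\longmapsto\int_J\cL_sf(yu_t)\diff t-|J|\,m(f)\,q_s(y)
\]
is negligible.
\end{prop}

\begin{proof}
We may assume $f\ge0$. Put $F_s=\cL_sf$ and
\[
F_s^{(n)}(y)=\frac1{2\pi}\int_{-\pi}^\pi F_s(yk_\theta)e^{-in\theta}\diff\theta,\qquad\text{so that }F_s^{(0)}=\sigma_sf.
\]
Fix a non-negative $f^*\in C_c^\infty(M)$ that equals $1$ on the $1$-neighbourhood of the support of $f$.

\textbf{Step 1: $F_s^{(0)}-m(f)q_s$ and $F_s^{(n)}$, $n\ne0$, are negligible.}
For any $\varepsilon>0$, we can approximate $f$ to within $\varepsilon f^*$ by a function $\chi*f_0$, with $\chi$ a radial mollifier and $f_0\in C_c^\infty(M)$ real. This changes each $F_s^{(n)}$ by at most $\varepsilon\sigma_sf^*$, which has norm $O(\varepsilon)$ by Proposition~\ref{prop:circle}. So we may assume in this step that $f=\chi*f_0$. The case $n=0$ is then Proposition~\ref{prop:circle}. By complex conjugation, it remains to treat $n\ge1$.

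Regard $\mathsf X,\mathsf Y,\Theta$ as vector fields on $X$, and let $\mathsf E=\mathsf X+i\mathsf Y$. Since $[\Theta,\mathsf E]=i\mathsf E$, the $n$-th Fourier coefficient of $\mathsf EF_s$ is $\mathsf EF_s^{(n-1)}$. Since $\Theta f=0$, the function $F_s$ is annihilated by $\mathrm{Ad}(a_{-s})\Theta=\cosh s\,\Theta-\sinh s\,\mathsf Y$. Also $\mathsf XF_s=-\partial_sF_s$. Hence $\mathsf EF_s=-\partial_sF_s+i\coth s\,\Theta F_s$. Taking Fourier coefficients and integrating, we get for $n\ge1$
\begin{equation}\label{eq:ladder}
(\partial_s+n\coth s)F_s^{(n)}=-\mathsf EF_s^{(n-1)},\qquad
F_s^{(n)}=-\int_0^s\Big(\frac{\sinh r}{\sinh s}\Big)^n\mathsf EF_r^{(n-1)}\diff r.
\end{equation}

We show by induction on $n\ge0$ that $\mathsf E^jF_s^{(n)}$ is negligible for all $j\ge0$ with $n+j\ge1$. For $j\ge1$ there is $\chi_j\in C_c^\infty(G)$, with integral zero, such that $\mathsf E^j(\chi*F)=\chi_j*F$ for all $F$. Thus
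\[
\mathsf E^jF_s^{(0)}(y)=\int_G\chi_j(g)\big(\sigma_sf_0(yg)-m(f_0)q_s(y)\big)\diff g.
\]
This is negligible by Proposition~\ref{prop:circle} and \eqref{eq:flat}. For the inductive step, apply $\mathsf E^j$ to the second formula in \eqref{eq:ladder}. The weight is at most $e^{r-s}$, and $\|\cdot\|_{(s)}\le(1+s-r)^C\|\cdot\|_{(r)}$. The function $r\mapsto\|\mathsf E^{j+1}F_r^{(n-1)}\|_{(r)}$ is bounded and tends to $0$, so the claim follows.

\textbf{Step 2: arcs of circles.}
Let $I$ be an arc of $\R/2\pi\Z$. Choose trigonometric polynomials $\psi_-\le\one_I\le\psi_+$ with $\int(\psi_+-\psi_-)$ arbitrarily small. Since $F_s\ge0$, Step 1 shows that
\begin{equation}\label{eq:arc}
\int_IF_s(yk_\theta)\diff\theta-|I|\,m(f)\,q_s(y)\quad\text{is negligible.}
\end{equation}

\textbf{Step 3: arcs of horocycles.}
For $t=\tan(\theta/2)$, matrix multiplication gives
\[
k_\theta a_{-s}=u_ta_{-s}\begin{pmatrix}1/\cos(\theta/2)&0\\-e^{-s}\sin(\theta/2)&\cos(\theta/2)\end{pmatrix}.
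\]
For $0\le t\le\delta$ and $s\ge0$, the last matrix is within $O(\delta)$ of the identity. By the uniform continuity of $f$,
\[
|F_s(yu_t)-F_s(yk_\theta)|\le\omega(\delta)\,\cL_sf^*(yk_\theta),\qquad\text{where }\omega(\delta)\to0\text{ as }\delta\to0.
\]
Moreover $\diff t=\frac12(1+O(\delta^2))\diff\theta$. Applying \eqref{eq:arc} to $f$ and to $f^*$, with $I=[0,2\arctan\delta]$, we obtain
\[
\limsup_{s\to\infty}\Big\|\int_0^\delta F_s(\cdot\,u_t)\diff t-\delta\,m(f)q_s\Big\|_{(s)}\le C\delta\,\big(\omega(\delta)+\delta^2\big).
\]
Cut $J$ into $N$ intervals of length $\delta=|J|/N$, and apply a right translate of this bound to each of them, using \eqref{eq:flat}. Summing and letting $N\to\infty$ completes the proof.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:f}]
\textbf{Item I.} Let $f\in C_c(M)$ be a probability density, and let $F_s=\cL_sf$. If $x$ has law $f\diff m$, then $xa_s$ has law $F_s\diff m$. Fix $\varepsilon\in(0,1)$ and set
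\[
W_s=\Big\{y\in X:\Big|\int_0^1F_s(yu_t)\diff t-q_s(y)\Big|>\varepsilon\,q_s(y)\Big\}.
\]
We claim that $\int_{W_s}F_s\diff m\to0$.

Let $\delta=\varepsilon/10$, and let $\Omega_s$ be the set of $y$ such that
\begin{gather*}
\int_0^{1+\delta}F_s(yu_t)\diff t\le(1+2\delta)q_s(y),\qquad
\int_\delta^1F_s(yu_t)\diff t\ge(1-2\delta)q_s(y),\\
\int_0^\delta|\nabla q_s|(yu_t)\diff t\le\delta\,q_s(y).
\end{gather*}
By Proposition~\ref{prop:llt}, Lemma~\ref{lem:liouville}(b) and Markov's inequality, $\int_{X\setminus\Omega_s}q_s\diff m\to0$. Let $y\in\Omega_s$ and $0\le t\le\delta$. Then $[\delta,1]\subset[t,t+1]\subset[0,1+\delta]$ and $|q_s(yu_t)-q_s(y)|\le\delta q_s(y)$, so $yu_t\notin W_s$. By the invariance of $m$ and Proposition~\ref{prop:llt},
\begin{align*}
\int_{W_s}F_s\diff m&=\int_X\frac1\delta\int_0^\delta(\one_{W_s}F_s)(yu_t)\diff t\diff m(y)\\
&\le\int_{X\setminus\Omega_s}\frac1\delta\int_0^\delta F_s(yu_t)\diff t\diff m(y)=\int_{X\setminus\Omega_s}q_s\diff m+o(1).
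\end{align*}
This proves the claim.

In view of \eqref{eq:obs}, the claim says that $S_Tf(x)/(Tq_s(xa_s))\to1$ in measure for $f\diff m$. By Hopf's theorem, $S_T\tilde f(x)/(Tq_s(xa_s))\to m(\tilde f)$ in the same sense, for every $\tilde f\in L^1(X)$. Since $f$ can be chosen positive on any given compact set, Item I follows.

\textbf{Item II.} For $f\in C_c(M)$, combine \eqref{eq:obs} with Proposition~\ref{prop:llt}. The statement for $f\in L^1(X)$ follows from Hopf's theorem, because $\|q_s\|_\infty=O(s^{-d/2})$.
\end{proof}

The next proof uses a quantitative form of Proposition~\ref{prop:circle}, established in Section~\ref{sec:H2}. Under (H2), for $s\ge1$ and every $f\in L^1(M)$ in the $L^2$-domain of $\Delta$,
\begin{equation}\label{eq:quant}
\|\sigma_sf-P_sf\|_\infty\le Cs^{-d/2-1}\big(\|f\|_1+\|(1-\Delta)f\|_2\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:nil}]
\textbf{Item (i).} By \eqref{eq:gauss}, $a(T)\asymp Ts^{-d/2}$. For $f,\tilde f\in C_c^\infty(M)$, Theorem~\ref{thm:f}.II and Proposition~\ref{prop:circle} give
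\[
\int_X\tilde f\,S_Tf\diff m=m(f)\,T\int_M(\sigma_s\tilde f)\,q_s+o(a(T))=\big(m(f)m(\tilde f)+o(1)\big)\,a(T),
\]
because $\int_Mq_s^2=p_{2s}(o,o)$. Squeezing $\one_A$ between such functions shows that $a_A(T)\sim a(T)$. Theorem~\ref{thm:f}.II, applied to a majorant of $\one_A$, gives $\|S_T\one_A\|_\infty=O(a(T))$.

Let $B'\subset A$. The functions $S_T\one_{B'}/a(T)$ are bounded in $L^\infty(X)$. Each of their weak-$*$ limit points as $T\to\infty$ is invariant under the flow, hence constant. By Hopf's theorem and bounded convergence, their integrals over $A$ tend to $m(A)m(B')$. So the constant is $m(B')$, which gives \eqref{eq:wre}.

\textbf{Item (ii).} For $s\ge1$, let $h_s=q_s/p_{2s}(o,o)$ and $Z_s(x)=h_s(xa_s)$. These functions are uniformly bounded. By Theorem~\ref{thm:f}.II, it suffices to show that
\begin{equation}\label{eq:asclt}
\lim_{V\to\infty}\frac1V\int_0^VZ_{e^v}\diff v=1\qquad\text{almost everywhere.}
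\end{equation}
Fix a probability density $f\in C_c^\infty(M)$, and write $\E$ for integration against $f\diff m$.

The norms $\|q_t\|_1$ and $\|(1-\Delta)q_t\|_2$ are bounded for $t\ge1$. So \eqref{eq:quant} and \eqref{eq:holder} give
\begin{equation}\label{eq:mean}
\E Z_s=\int_Mf\,\sigma_sh_s=\int_Mf\,\frac{q_{2s}}{q_{2s}(o)}+O(1/s)=1+O(s^{-\eta}).
\end{equation}
Now let $1\le s\le s'/2$ and $r=s'-s$. The same two estimates give, for $z\in M$,
\[
\sigma_rh_{s'}(z)=\frac{q_{2s'-s}(z)}{q_{2s'}(o)}+O(1/s')=1+O\bigg(\Big(\frac{s+\rho(o,z)^2}{s'}\Big)^\eta\bigg).
\]
Since $h_s(z)\le Ce^{-c\rho(o,z)^2/s}$, we have $\|h_s\cdot(\sigma_rh_{s'}-1)\|_\infty\le C(s/s')^\eta$. Therefore
\begin{equation}\label{eq:bent}
\frac1{2\pi}\int_{-\pi}^\pi\E\big[h_s(xa_s)\,h_{s'}(xa_sk_\theta a_r)\big]\diff\theta=\E Z_s+O\big((s/s')^\eta\big).
\end{equation}

We now straighten the broken geodesic in \eqref{eq:bent}. For $|\theta|<\pi$, write $a_sk_\theta a_r=k'a_\ell k''$, with rotations $k',k''$ and $\ell\ge0$. The hyperbolic law of cosines gives $\cosh\ell\ge\cos^2(\theta/2)\cosh s'$, so that
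\[
0\le s'-\ell\le b(\theta):=\log2-2\log\cos(\theta/2).
\]
Hence the point $a_sk_\theta a_ri\in\Hy$ is within $b(\theta)$ of $k'a_{s'}i$. Since hyperbolic triangles are thin, $a_si$ is within $b(\theta)/2+C$ of the segment from $i$ to $k'a_\ell i$, and so within $b(\theta)+2C$ of $k'a_si$. By \eqref{eq:holder},
\[
h_s(xa_s)\,h_{s'}(xa_sk_\theta a_r)=Z_s(xk')\,Z_{s'}(xk')+O\big((1+b(\theta))\,s^{-\eta}\big).
\]
The measure $f\diff m$ is invariant under rotations, and $b$ is integrable. So the left side of \eqref{eq:bent} equals $\E[Z_sZ_{s'}]+O(s^{-\eta})$. Together with \eqref{eq:mean}, this yields
\[
\big|\E[(Z_s-1)(Z_{s'}-1)]\big|\le C\big(s^{-\eta}+(s/s')^\eta\big)\qquad\text{for }1\le s\le s',
\]
the case $s>s'/2$ being trivial.

It follows that $\E\big[\big(\frac1V\int_0^V(Z_{e^v}-1)\diff v\big)^2\big]=O(1/V)$. This is summable along $V=n^2$, so \eqref{eq:asclt} holds along that sequence, almost everywhere for $f\diff m$. The full limit follows since $Z_s$ is bounded. As $f$ is arbitrary, this proves (ii).

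\textbf{Item (iii).} Formula \eqref{eq:second}, applied to indicator functions, defines a generalized law of large numbers for $m$. The other measures are excluded by the squashability argument of \cite{A97,LS06}. Let $\mu$ be one of them, and let $0<\mu(B)<\infty$. By (E2) there is a deck transformation $\gamma$, preserving the class of $\mu$, with $\mu(\gamma B)\ne\mu(B)$. But $\one_{\gamma B}(\gamma xu_t)=\one_B(xu_t)$ for all $x$ and $t$, so no map $\mathsf L$ can return both values.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noscale}]
Let $L(s)=\log(T/a(T))$. We claim that for every $K>0$,
\[
\liminf_{s\to\infty}\int_{\{|\log q_s+L(s)|\le K\}}q_s=0.
\]
Otherwise Proposition~\ref{prop:levels} applies, and gives $\|q_s\|_\infty\ge e^{-L(s)-K}\ge e^{-K}s^{-C}$ for all large $s$. This contradicts (K4).

We can thus choose $s_n\to\infty$ such that the sets $N_n=\{|\log q_{s_n}+L(s_n)|\le n\}\subset M$ satisfy $\int_{N_n}q_{s_n}\to0$. For any probability density $\tilde f\in C_c^\infty(M)$, Proposition~\ref{prop:circle} gives
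\[
\int_X\tilde f(x)\,\one_{N_n}(xa_{s_n})\diff m(x)=\int_{N_n}\sigma_{s_n}\tilde f\longrightarrow0.
\]
Hence $\big|\log\big(T_nq_{s_n}(xa_{s_n})/a(T_n)\big)\big|\to\infty$ locally in measure, where $T_n=e^{s_n}$. The first assertion now follows from Theorem~\ref{thm:f}.I.

Suppose that \eqref{eq:wre} holds for some set $A$. Apply the first assertion with $f=\one_A$ and the continuous function $a=a_A$, and let $R_n=S_{T_n}\one_A/a_A(T_n)$. By \eqref{eq:wre} and the Vitali--Hahn--Saks theorem, the sequence $(R_n)$ is uniformly integrable on $A$. Since $|\log R_n|\to\infty$ in measure on $A$, it follows that $R_n\to0$ in $L^1(A)$. This contradicts $\int_AR_n\diff m=m(A)^2$.
\end{proof}

\subsection{Uniform comparison. Proof of Proposition~\ref{prop:circle} under (H2)}\label{sec:H2}

On $L^2(M)$ we have $\sigma_s=\varphi_s(-\Delta)$, where $\varphi_s$ is the spherical function. By Lemma~\ref{lem:spherical} and the spectral theorem, for $s\ge1$,
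\[
\sigma_s-P_s=s^{-1}P_{s/4}\,b_s(\Delta)\,P_{s/4}+e^{-s/8}\,\tilde b_s(\Delta),
\]
where the Borel functions $b_s,\tilde b_s$ are bounded uniformly in $s$.

The norms of $P_t\colon L^1\to L^2$ and $P_t\colon L^2\to L^\infty$ both equal $\sup_zp_{2t}(z,z)^{1/2}$. This is $O(t^{-d/4})$ for $t\ge1/4$, by \eqref{eq:gauss}, and $O(t^{-1/2})$ for $t\le1$, since $M$ is a surface of bounded geometry. So the first term has norm $O(s^{-d/2-1})$ from $L^1$ to $L^\infty$. Moreover $(1-\Delta)^{-1}=\int_0^\infty e^{-t}P_t\diff t$ is bounded from $L^2$ to $L^\infty$, whence $\|\tilde b_s(\Delta)f\|_\infty\le C\|(1-\Delta)f\|_2$. This proves \eqref{eq:quant}.

For $f\in C_c^\infty(M)$, the symmetry of $p_s$ and \eqref{eq:holder} give $\|P_sf-m(f)q_s\|_\infty=O(s^{-d/2-\eta})$. The proposition follows. \qed

\subsection{Comparison in $L^1$. Proof of Proposition~\ref{prop:circle} under (H1)}\label{sec:H1}

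Here $L^2$ estimates are not enough, since the heat may be spread over a region of superpolynomial volume. Roughly speaking, $P_s$ is an average of the $\sigma_r$ over $r=s+O(\sqrt s)$. We will show that $\sigma_rf$ is almost constant on this range.

Fix $f\in C_c^\infty(M)$. In this subsection $\|\cdot\|$ is the norm of $L^1(M)$. Let $\zeta\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Define
\[
v\colon\R\to L^1(M),\qquad v(s)=\zeta(s)\,\sigma_sf.
\]
By \eqref{eq:darboux}, the functions $v$, $v'$ and $v''$ are bounded. By \eqref{eq:darboux} and Lemma~\ref{lem:exact}, applied to $\Delta f$,
\begin{equation}\label{eq:vprime}
\|v'(s)\|\to0\qquad\text{as }s\to\infty.
\end{equation}

\textbf{Step 1: the heat semigroup acts on $v$ as a Gaussian average.}
Let $Q=\partial_s^2+\partial_s$. The semigroup that it generates is
\[
e^{tQ}v(s)=\int_\R v(s+x)\,\gamma_t(x)\diff x,\qquad\gamma_t(x)=(4\pi t)^{-1/2}e^{-(x-t)^2/4t},
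\]
and $\int_0^\infty\gamma_t(x)\diff t=\min(1,e^x)$. We claim that for all $t>0$ and $s\in\R$,
\begin{equation}\label{eq:duhamel}
\|e^{tQ}v(s)-P_tv(s)\|+\|Qe^{tQ}v(s)-\Delta P_tv(s)\|\le C\min(1,e^{-s}).
\end{equation}
Put $b=Qv-\Delta v$. Then $b(s)=0$ for $s\le1$, and $b(s)=(1-\coth s)v'(s)$ for $s\ge2$. Hence $\|b(s)\|\le Ce^{-2s}\one_{\{s\ge0\}}$. The same bound holds for $\Delta b$, as one sees by replacing $f$ with $\Delta f$. Differentiating $P_{t-r}e^{rQ}v$ in $r$ gives
\[
e^{tQ}v-P_tv=\int_0^tP_{t-r}e^{rQ}b\diff r,\qquad
Qe^{tQ}v-\Delta P_tv=e^{tQ}b+\int_0^tP_{t-r}e^{rQ}\Delta b\diff r.
\]
At the point $s$, each of the two integrals has norm at most
\[
C\int_0^\infty e^{-2x}\min(1,e^{x-s})\diff x\le C\min(1,e^{-s}).
\]
The same bound holds for $e^{tQ}b$, because $e^{tQ}$ is positive and fixes the functions $1$ and $e^{-s}$. This proves \eqref{eq:duhamel}.

\textbf{Step 2: one band of frequencies.}
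Choose a Schwartz function $\phi$ on $\R$ whose Fourier transform $\hat\phi(\xi)=\int\phi(x)e^{-ix\xi}\diff x$ equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For any kernel, a subscript $\tau$ denotes the dilation $\phi_\tau(x)=\tau^{-1}\phi(x/\tau)$. Let $\psi=\phi-\phi_2$, so that $\hat\psi$ is supported in $\{\frac12\le|\xi|\le2\}$.

Fix $\Lambda\ge1$; in this step, constants may depend on $\Lambda$. For $\tau\ge1$, put
\[
t=\frac{\tau^2}{4\Lambda^2},\qquad\varepsilon_\tau=\tau\,\|\Delta P_t\|_{L^1\to L^1},\qquad w=\psi_\tau*v.
\]
By Lemma~\ref{lem:liouville}(a), $\varepsilon_\tau\to0$ as $\tau\to\infty$. We claim that there is $\tau_0$ such that
\begin{equation}\label{eq:band}
\|\psi_\tau*v(s)\|\le C\,\frac{\varepsilon_\tau\tau^2+1}{s}\qquad\text{for }\tau\ge\tau_0\text{ and }s\ge2t.
\end{equation}

At the frequency $\xi/\tau$, the operator $\tau Qe^{tQ}$ has symbol $e^{it\xi/\tau}(i\xi-\xi^2/\tau)e^{-\xi^2/4\Lambda^2}$. Take $\vartheta\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ on the support of $\hat\psi$, and define $\kappa$ by
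\[
\hat\kappa(\xi)=\frac{\vartheta(\xi)\,e^{\xi^2/4\Lambda^2}}{i\xi-\xi^2/\tau}.
\]
The Schwartz seminorms of $\kappa$ are bounded uniformly in $\tau\ge1$, and comparing symbols gives
\[
w(s)=\tau\,\big(\kappa_\tau*Qe^{tQ}w\big)(s-t).
\]
Let $s\ge2t$, so that $s-t\ge s/2$ and $\tau^2\le Cs$. By \eqref{eq:duhamel} and the rapid decay of $\kappa*\psi$, replacing $Qe^{tQ}w$ with $\Delta P_tw$ in this identity causes an error of at most $C\tau\big((\tau/s)^3+e^{-s/4}\big)\le C/s$. Thus
\begin{equation}\label{eq:contract}
\|w(s)\|\le\varepsilon_\tau\int_\R|\kappa_\tau(x)|\,\|w(s-t-x)\|\diff x+\frac Cs\qquad\text{for }s\ge2t.
\end{equation}

For $S\ge2t$, let $\omega(s)=\max(t,\min(s,S))$ and $N=\sup_{s\in\R}\omega(s)\|w(s)\|$. Since $\|w\|\le C$, the number $N$ is finite, and $\omega(s)\|w(s)\|\le Ct$ for $s\le2t$. Now let $s\ge2t$. If $|x|\le s/4$, then $\omega(s-t-x)\ge\omega(s)/4$. The range $|x|>s/4$ contributes at most $C\tau/s$ to the integral in \eqref{eq:contract}. Hence
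\begin{equation}\label{eq:boot}
\omega(s)\|w(s)\|\le C\varepsilon_\tau(N+\tau)+C\qquad\text{for }s\ge2t.
\end{equation}
Choose $\tau_0$ so that $C\varepsilon_\tau\le\frac12$ and $t\ge\tau$ for all $\tau\ge\tau_0$. Then $N\le Ct+N/2$, so $N\le Ct$ with $C$ independent of $S$. Inserting this in \eqref{eq:boot} and letting $S\to\infty$ proves \eqref{eq:band}.

\textbf{Step 3: $v$ is almost constant on the scale $\sqrt s$.}
We show that for every $R>0$,
\begin{equation}\label{eq:slow}
\lim_{s\to\infty}\ \sup_{|s'-s|\le R\sqrt s}\|v(s')-v(s)\|=0.
\end{equation}
Fix $\Lambda$, and take $\tau_0$ in Step 2 to be a power of $2$. For large $s$, let $\tau_1$ be the power of $2$ in $[\Lambda\sqrt s,2\Lambda\sqrt s)$. With $\tau$ running over powers of $2$,
\[
v=(v-\phi_{\tau_0}*v)+\sum_{\tau_0\le\tau<\tau_1}\psi_\tau*v+\phi_{\tau_1}*v.
\]
We evaluate this at points $s'\ge s/2$. The first term is $o(1)$ as $s\to\infty$, by \eqref{eq:vprime}. In the sum we have $\tau\le\Lambda\sqrt s$, so $2t\le s/2\le s'$ and \eqref{eq:band} applies. Since $\varepsilon_\tau\to0$, the sum has norm at most
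\[
\frac Cs\sum_{\tau_0\le\tau\le\Lambda\sqrt s}(\varepsilon_\tau\tau^2+1)=o(1).
\]
The last term has derivative at most $\|\phi'\|_{L^1(\R)}\|f\|/\tau_1$. So the upper limit in \eqref{eq:slow} is at most $R\|\phi'\|_{L^1(\R)}\|f\|/\Lambda$. Letting $\Lambda\to\infty$ proves \eqref{eq:slow}.

\textbf{Step 4: conclusion.}
Fix $s_0\ge2$. The density $\gamma_t$ has mean $t$ and variance $2t$, and $v$ is bounded. So \eqref{eq:slow} gives $\|e^{tQ}v(s_0)-v(t)\|\to0$ as $t\to\infty$. By Lemma~\ref{lem:liouville}(c), $\|P_tv(s_0)-m(f)q_t\|\to0$. By \eqref{eq:duhamel},
\[
\limsup_{t\to\infty}\|\sigma_tf-m(f)q_t\|\le Ce^{-s_0}.
\]
Letting $s_0\to\infty$ completes the proof. \qed

\subsection{Level sets of the heat kernel. Proof of Proposition~\ref{prop:levels}}\label{sec:levels}

Fix $t_1\ge t_0$ and put $L_1=L(t_1)$. We may assume $L_1\ge\max(1,L(t_0))$. The constants below do not depend on $t_1$. Choose a non-negative $\varphi\in C_c^\infty((-K-1,K+1))$ equal to $1$ on $[-K,K]$. The amount of heat near the level $e^{-l}$ is measured by
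\[
N(t,l)=\int_Mq_t\,\varphi(\log q_t+l).
\]
We estimate its total variation
\[
\mathcal V=\int_{L(t_0)}^{L_1}\int_{t_0}^{t_1}|\partial_tN(t,l)|\diff t\diff l
\]
from both sides.

\textbf{Lower bound.} Let $l\in[L(t_0),L_1]$. By continuity there is $t\in[t_0,t_1]$ with $L(t)=l$, and then $N(t,l)\ge c$. So the inner integral is at least $c-N(t_0,l)$. Since $\int_\R N(t_0,l)\diff l=\int_\R\varphi$, we get
\[
\mathcal V\ge cL_1-C.
\]

\textbf{Upper bound.} By (K1), the integrand defining $N$ has compact support, locally uniformly in $t$. Hence
\[
\partial_tN(t,l)=\int_M\partial_tq_t\cdot(\varphi+\varphi')(\log q_t+l).
\]
Let $\beta=e^{-L_1-K-1}$. For $l\le L_1$, this integrand vanishes outside $\{q_t\ge\beta\}$, a set of area at most $1/\beta$. So the function $h=\operatorname{sign}(\partial_tq_t)\one_{\{q_t\ge\beta\}}$ satisfies $\|h\|_\infty^2+\beta\|h\|_2^2\le2$. By the first part of Lemma~\ref{lem:entropy},
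\[
\int_{L(t_0)}^{L_1}|\partial_tN(t,l)|\diff l\le C\int_Mh\,\partial_tq_t\le\frac Ct\Big(\int_{t/2}^tI_\beta^o(r)\diff r\Big)^{1/2}.
\]
Integrate in $t$, and apply the Cauchy--Schwarz inequality for the measure $\diff t/t$. By Fubini's theorem and the second part of Lemma~\ref{lem:entropy},
\[
\mathcal V\le C(\log t_1)^{1/2}\Big(\log2\int_1^\infty I_\beta^o(r)\diff r\Big)^{1/2}\le C\sqrt{L_1\log t_1}.
\]

The two bounds give $cL_1\le C+C\sqrt{L_1\log t_1}$, and therefore $L_1\le C\log t_1$. \qed

\appendix
\section{An estimate for spherical functions}

Write $\lambda\ge0$ as $\lambda=\alpha(1-\alpha)$, with $\alpha\in[0,\frac12]\cup(\frac12+i\R)$. The spherical function of $\Hy$ with eigenvalue $-\lambda$ is (see \cite{He})
\[
\varphi_s(\lambda)=\frac1{2\pi}\int_{-\pi}^\pi\big(e^s\cos^2(\theta/2)+e^{-s}\sin^2(\theta/2)\big)^{-\alpha}\diff\theta.
\]
The integral is unchanged when $\alpha$ is replaced by $1-\alpha$.

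\begin{lemma}\label{lem:spherical}
Let $s\ge1$. Then $|\varphi_s(\lambda)-e^{-s\lambda}|$ is at most $Cs^{-1}e^{-s\lambda/2}$ for $0\le\lambda\le\frac3{16}$, and at most $Ce^{-s/8}$ for $\lambda\ge\frac3{16}$.
\end{lemma}

\begin{proof}
Let $\lambda\le\frac3{16}$, so that $0\le\alpha\le\frac14$. The expression in brackets lies between $e^s\cos^2(\theta/2)$ and $e^s$. Therefore
\[
1\le e^{s\alpha}\varphi_s(\lambda)\le\frac1{2\pi}\int_{-\pi}^\pi\cos(\theta/2)^{-2\alpha}\diff\theta\le1+C\alpha.
\]
Since $\lambda\le\alpha\le\lambda+2\lambda^2$, we obtain
\[
|\varphi_s(\lambda)-e^{-s\lambda}|\le C(\lambda+s\lambda^2)e^{-s\lambda}\le Cs^{-1}e^{-s\lambda/2}.
\]

If $\lambda\ge\frac3{16}$, then $\operatorname{Re}\alpha\in[\frac14,\frac12]$, and $|\varphi_s(\lambda)|$ is at most the integral with $\alpha$ replaced by $\operatorname{Re}\alpha$. As a function of real $\alpha$, the integral is convex and symmetric about $\frac12$. Hence $|\varphi_s(\lambda)|\le\varphi_s(\frac3{16})\le Ce^{-s/4}$, while $e^{-s\lambda}\le e^{-s/8}$.
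\end{proof}

\end{document}
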